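# Generators and relations for the cohomological Hall algebra of a quiver

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schiffmann and Vasserot found generators of the cohomological Hall algebra $Y^1$ of an arbitrary quiver. We find a complete set of relations, given by one explicit formula. For a quiver without loops the presentation holds over the equivariant cohomology ring of a point, without localization and for every torus. For a general quiver it holds after inverting explicit linear forms attached to the loops. In particular, it presents the localized preprojective cohomological Hall algebra of every quiver. We also obtain, by generators and relations, a Lie algebra whose character is given by the full Kac polynomials of a loop-free quiver.

## 1. Introduction

### 1.1. Setting

Let $Q=(I,\Omega)$ be a finite quiver. The torus $T=(\mathbb C^*)^\Omega\times\mathbb C^*$ rescales the arrows of the double quiver. Write
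$$R=H_T^*(\mathrm{pt},\mathbb Q)=\mathbb Q[\hbar,\ t_e\ (e\in\Omega)],$$
where $e$ has weight $t_e$ and the opposite arrow $e^*$ has weight $-\hbar-t_e$. Let $\theta$ and $\theta^*$ be the cocharacters scaling all arrows $e$ and all arrows $e^*$, respectively.

Let $\Lambda^1(v)$ be the strongly semi-nilpotent variety of [SV]. When $Q$ has no loops it is Lusztig's nilpotent variety. The cohomological Hall algebra is
$$Y^1=\bigoplus_{v\in\mathbb N^I}H_*^{T\times G(v)}(\Lambda^1(v)).$$
We twist its product by $(-1)^{\chi(v,v')}$, where $\chi$ is the Euler form. This only changes signs in the relations.

Let $K=\operatorname{Frac}R$. By [SV, Theorem B(d)], $Y^1\otimes_RK$ is the localized preprojective cohomological Hall algebra $Y_K$.

### 1.2. Previous results

*Generators.* Theorem B(e) of [SV] gives generators of $Y_K$ in the dimensions $l\delta_i$, and [SV, Theorem 5.18] gives generators over $R$. Neguț [N] showed that the dimensions $\delta_i$ suffice for $Y_K$. Jindal–Neguț [JN] and Muthiah–Weekes [MW] proved that the localized shuffle algebra defined by wheel conditions is generated in these dimensions. They also gave generators and a shuffle description of a different integral form, the loop-nilpotent one. Davison–Hennecart [DH] proved tautological generation of preprojective BPS cohomology.

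*Relations.* Botta–Davison [BD] and Schiffmann–Vasserot [SV2] identified $Y_K$ with a half of the Maulik–Okounkov Yangian. Davison–Hennecart–Schlegel Mejia [DHS] identified the BPS subalgebra with the enveloping algebra of half of a generalized Kac–Moody algebra. Explicit presentations of the whole algebra are known in finite type, for the Jordan quiver, and in affine type; see [DPSSV] and [J]. In localized K-theory, Neguț–Sala–Schiffmann [NSS] gave a presentation for every quiver.

To my knowledge, no presentation of the cohomological algebra was known for a wild quiver, and no unlocalized presentation for a wild quiver was known in either theory. Even for quivers without loops or multiple edges, [MW, §1] notes that it is unclear whether the Borel Yangian defined by the usual relations maps injectively to the algebra studied there.

### 1.3. Results

Let $F$ be the free $R$-algebra on symbols $x_{i,k}$ with $i\in I$ and $k\ge0$. The symbol $x_{i,k}$ has *weight* $\delta_i$ and *degree* $k$, and $\hbar,t_e$ have degree 1. For $g\in R[z_1,\dots,z_n]$, define
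$$\langle g\mid x_{i_1}(z_1)\cdots x_{i_n}(z_n)\rangle\in F$$
by the $R$-linear rule $z_1^{k_1}\cdots z_n^{k_n}\mapsto x_{i_1,k_1}\cdots x_{i_n,k_n}$. We use the same notation with other names for the variables, and with commutators in place of products.

For $i,j\in I$, possibly equal, put
$$P_{ij}(x)=\prod_{e:j\to i}(t_e+x)\prod_{e:i\to j}(t_e+\hbar-x),\qquad a_{ij}=\deg P_{ij}.$$
Then
$$P_{ji}(-x)=P_{ij}(x+\hbar).\tag{1}$$
The divided difference of a polynomial $P$ is the symmetric polynomial
$$P[u_1,\dots,u_r]=\sum_{s}\frac{P(u_s)}{\prod_{b\ne s}(u_s-u_b)}.$$

Let $1\le r\le a_{ij}+1$, and let $f\in R[z_1,\dots,z_r,w]$ be symmetric in the $z_b$. Write $y_b=z_b-w$ and define
$$\boxed{\ \rho_{ij}^r(f)=\sum_{k=0}^r(-1)^k\binom rk\Big\langle fD_kE_k\ \Big|\ x_i(z_1)\cdots x_i(z_k)\,x_j(w)\,x_i(z_{k+1})\cdots x_i(z_r)\Big\rangle\ }$$
where
$$D_k=P_{ij}[y_1+\hbar,\dots,y_k+\hbar,\ y_{k+1},\dots,y_r],$$
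$$E_k=\prod_{b<c}P_{ii}(z_c-z_b)\cdot\Big(\prod_{b\le k}(y_b-\hbar)\prod_{b>k}(y_b+\hbar)\Big)^{\delta_{ij}}.$$

If $i\ne j$ and $i$ has no loop, then $E_k=1$. In that case $r=1$ gives the usual quadratic relation and $r=a_{ij}+1$ gives the Serre relation. For $i=j$ and $r=1$, formula (1) gives
$$\rho^1_{ii}(f)=\big\langle (f(u_1,u_2)+f(u_2,u_1))(u_2-u_1+\hbar)P_{ii}(u_2-u_1)\ \big|\ x_i(u_1)x_i(u_2)\big\rangle.\tag{2}$$

Let $J\subset F$ be the two-sided ideal generated by all $\rho_{ij}^r(f)$. Let $S\subset R$ be the multiplicative set generated by the forms
$$n\hbar+\sum_{e:i\to i}m_et_e\qquad(i\in I,\ n\in\mathbb Z,\ m_e\in\mathbb N\text{ not all zero}).$$
Thus $S=\{1\}$ when $Q$ has no loops.

**Theorem 1.** *For every quiver, the assignment $x_{i,k}\mapsto c_1^k\cap[\Lambda^1(\delta_i)]$, where $c_1$ is the tautological Chern class, defines an isomorphism*
$$S^{-1}(F/J)\ \cong\ S^{-1}Y^1.$$
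*In particular:*

1. *If $Q$ has no loops, then $F/J\cong Y^1$ as $R$-algebras. The specialized relations present $Y^1$ for every subtorus of $T$, including the trivial one.*
2. *For arbitrary $Q$, the relations present $Y_K$. The same holds for the localized algebra of every subtorus containing $\theta$ and $\theta^*$.*

**Theorem 2.**

1. *Let $Q$ have no loops, and let $i\ne j$. Every weight-homogeneous set of defining relations for $Y^1$ in the generators $x_{i,k}$ contains a relation of weight $r\delta_i+\delta_j$ for each $1\le r\le a_{ij}+1$.*
2. *For arbitrary $Q$ and the full torus $T$, the relations with $r\le2$ suffice to present $Y_K$.*

Part 2 is the cohomological analogue of the theorem of [NSS]. Part 1 shows that the unlocalized algebra behaves differently: quadratic, cubic and Serre relations together are insufficient as soon as some $a_{ij}\ge3$.

For $Q$ without loops, let $\mathfrak n$ be the Lie algebra over $\mathbb Q$ with generators $x_{i,k}$ and relations $[x_{i,k},x_{i,l}]=0$ and
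$$\big\langle f\cdot h_{a_{ij}+1-r}(y_1,\dots,y_r)\ \big|\ \operatorname{ad}x_i(z_1)\cdots\operatorname{ad}x_i(z_r)\,x_j(w)\big\rangle=0.\tag{3}$$
Here $i\ne j$, $1\le r\le a_{ij}+1$, $f$ is any polynomial, and $h_d$ is the complete symmetric polynomial. Let $A_v(q)$ be the Kac polynomial of $Q$.

**Theorem 3.** *If $Q$ has no loops, the non-equivariant algebra $Y^1\otimes_R\mathbb Q$ is isomorphic to $U(\mathfrak n)$, and*
$$\sum_d\dim\mathfrak n_{v,d}\ q^d=\frac{A_v(q)}{1-q}.$$

The degree zero part of $\mathfrak n$ is the positive part of the Kac–Moody algebra of $Q$. So Theorem 3 extends Kac's constant term conjecture, proved by Hausel, to all coefficients, using an explicitly presented Lie algebra.

When $Q$ has no loops and all $a_{ij}\le1$, setting $t_e=-\hbar/2$ turns our relations into Drinfeld's relations for half of the Kac–Moody Yangian. We obtain a PBW theorem: the algebra defined by those relations is a flat deformation of $U(\mathfrak n)$ over $\mathbb Q[\hbar]$, with character determined by Theorem 3.

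For quivers with loops we do not obtain a presentation of $Y^1$ over $R$ itself. Some localization is needed with our generators. Indeed, if $i$ carries a loop, then $\Lambda^1(2\delta_i)$ has two irreducible components, while $F$ has dimension one in weight $2\delta_i$ and degree 0.

### 1.4. Method

We first treat loop-free quivers with all parameters zero. We bound the vacuum module of a Laurent version of $\mathfrak n$ from above by Hua's formula. Geometry bounds $U(\mathfrak n)$ from below. The two bounds force the kernel of the presentation map to be finite-dimensional in each weight, and a translation symmetry then forces it to vanish. Loops are removed by a local comparison with a loop-free quiver.

The correlation functions and the filtration in §3 follow Feigin–Stoyanovsky [FS]. Passing between nonnegative modes and a vacuum module is a standard vertex algebra device, used for quivers without potential by Dotsenko–Mozgovoy [DM]. The relations (3) are modelled on those of Chari–Pressley's Weyl modules. Deformed versions of the divisibility conditions in §3 appear in [JN] and [MW], and [MW] connects them with Hua's formula.

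## 2. The shuffle algebra

Let $Z_v=R[z_{i,a}: i\in I,\ 1\le a\le v_i]^{\mathfrak S_v}$, where $\mathfrak S_v=\prod_i\mathfrak S_{v_i}$. We say that $z_{i,a}$ has *colour* $i$, and we write $|v|=\sum v_i$. The shuffle algebra is $\mathrm{Sh}=\bigoplus_vZ_v$, with kernel
$$\zeta_{ij}(x)=\Big(\frac{x+\hbar}{x}\Big)^{\delta_{ij}}P_{ij}(x).$$
The homomorphism $\pi:F\to\mathrm{Sh}$ with $x_{i,k}\mapsto z_{i,1}^k$ is given by
$$\pi\langle g\mid x_{i_1}(z_1)\cdots x_{i_n}(z_n)\rangle=\sum_\varphi\varphi\Big(g\prod_{a<b}\zeta_{i_ai_b}(z_a-z_b)\Big).\tag{4}$$
Here $\varphi$ runs over the colour-preserving bijections from $\{z_1,\dots,z_n\}$ to $\{z_{i,a}\}$.

The weight space $F_v$ is a sum of polynomial rings, one for each word of weight $v$. It is therefore a finitely generated $Z_v$-module, and $\pi$ is $Z_v$-linear. The power sums in the variables of one colour act on $F$ by derivations. They preserve the span of the $\rho^r_{ij}(f)$, so $J_v$ is a $Z_v$-submodule.

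Write $\operatorname{ch}M=\sum\dim M_{v,d}\,q^d\tau^v$ and $\operatorname{Exp}(\sum c_{v,d}q^d\tau^v)=\prod(1-q^d\tau^v)^{-c_{v,d}}$. We use the following known results.

**(F1)** [SV, Theorem 3.2(d)] $Y^1$ is a free graded $R$-module. By the Gysin sequence, the algebra attached to a subtorus $T'$ is therefore $Y^1\otimes_RH^*_{T'}$.

**(F2)** [SV, Proposition 4.6 and Remark 4.7; see [YZ] for the shuffle formula] If $T'$ contains $\theta,\theta^*$, then pushforward to the representation space of the double quiver is an injective algebra map
$$Y^1\otimes_R H^*_{T'}\to\mathrm{Sh}\otimes_R H^*_{T'},$$
which is $Z_v$-linear in weight $v$. We identify $Y^1$ with its image in $\mathrm{Sh}$.

**(F3)** [SV, Propositions 5.8 and 5.12] $Y^1$ is generated by the subspaces $Z_{l\delta_i}\Gamma_{i,l}$, where
$$\Gamma_{i,l}=\prod_{e:i\to i}\ \prod_{1\le b,c\le l}(t_e+z_{i,b}-z_{i,c})$$
is the class of the subspace on which all arrows of $Q$ vanish.

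**(F4)** [SV, Theorem 5.4] If $Q$ has no loops, so that 1-nilpotency is no condition, then
$$\operatorname{ch}(Y^1\otimes_R\mathbb Q)=\operatorname{Exp}\Big(\sum_{v\ne0}\frac{A_v(q)}{1-q}\tau^v\Big).$$

**(F5)** (Hua's formula [H]) For partitions $\mu,\nu$ put $(\mu,\nu)=\sum_{b,c}\min(\mu_b,\nu_c)$, and let $m_r(\mu)$ be the number of parts equal to $r$. With coefficients expanded in $\mathbb Q((q^{-1}))$,
$$\sum_{\mu=(\mu^i)_{i\in I}}\frac{q^{\sum_{e:i\to j}(\mu^i,\mu^j)-\sum_i(\mu^i,\mu^i)}}{\prod_{i,r}\prod_{k=1}^{m_r(\mu^i)}(1-q^{-k})}\,\tau^{(|\mu^i|)_i}=\operatorname{Exp}\Big(\sum_{v\ne0}\frac{A_v(q)}{q-1}\tau^v\Big).$$

The map in Theorem 1 differs from $\pi$ by rescaling $x_{i,k}$ by $\Gamma_{i,1}\in S$. This rescaling preserves $S^{-1}J$. So we must prove
$$S^{-1}\pi(F)=S^{-1}Y^1,\qquad S^{-1}\ker\pi=S^{-1}J.\tag{5}$$
Statements 1 and 2 of Theorem 1 then follow from (F1), because no element of $S$ vanishes on the torus generated by $\theta,\theta^*$.

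We will use the identity
$$\sum_{\sigma\in\mathfrak S_m}\sigma\prod_{b<c}\frac{y_b-y_c+\hbar}{y_b-y_c}=m!\,.\tag{6}$$
It holds because the left side is a polynomial of degree zero, which can be evaluated at $\hbar=0$.

**Lemma 4.** $J\subset\ker\pi$.

*Proof.* Write $P=P_{ij}$ and apply (4) to $\rho^r_{ij}(f)$. By (1), the product of $E_k$ with the factors $\zeta$ of the $k$-th word equals
$$\Theta\cdot\prod_{b<c}\frac{y_b-y_c+\hbar}{y_b-y_c}\prod_{b\le k}P(y_b)\prod_{c>k}P(y_c+\hbar),$$
where
$$\Theta=\prod_{b\ne c}P_{ii}(y_b-y_c)\prod_b\Big(\frac{y_b^2-\hbar^2}{y_b}\Big)^{\delta_{ij}}.$$
The factor $f\Theta$ is symmetric in the $z_b$ and independent of $k$. By (6), summing over the permutations of $z_1,\dots,z_r$ gives $r!\,f\Theta$ times
$$\sum_{B\sqcup C=\{1,\dots,r\}}(-1)^{|B|}\,P[y_B+\hbar,\,y_C]\;W(B,C),$$
where
$$W(B,C)=\prod_{b\in B}P(y_b)\prod_{c\in C}P(y_c+\hbar)\prod_{b\in B,\,c\in C}\frac{y_b-y_c+\hbar}{y_b-y_c}.$$
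It suffices to show that this sum is zero.

Expand each divided difference as a sum over $s$. Fix $s$ and a decomposition $B'\sqcup C'$ of the remaining indices. The $s$-th term for $(B'\cup\{s\},C')$ and the $s$-th term for $(B',C'\cup\{s\})$, without the sign $(-1)^{|B|}$, are both equal to
$$W(B',C')\,\frac{P(y_s)P(y_s+\hbar)}{\prod_{b\ne s}(y_s-y_b)}.$$
They occur with opposite signs, so all terms cancel. ∎

## 3. Quivers without loops

In this section $Q$ has no loops. By (F3) and (6), $\pi(F)=Y^1$. Put
$$U=(F/J)\otimes_R\mathbb Q,\qquad Y_0=Y^1\otimes_R\mathbb Q.$$
By Lemma 4 there is a surjection $U\to Y_0$. Until §3.4 all parameters $\hbar,t_e$ are set to zero.

### 3.1. The Lie algebra

For $i\ne j$ we now have $P_{ij}=\pm x^{a_{ij}}$. Hence $D_k=\pm h_{a_{ij}+1-r}(y)$ is symmetric and independent of $k$, and $\rho^r_{ij}(f)$ is the left side of (3) up to sign. The relations (2) say that $[x_{i,k},x_{i,l}]=0$. Given these, (3) depends only on the symmetrization of $f$. Therefore $U=U(\mathfrak n)$.

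**Lemma 5.** *Let $i\ne j$, $r\ge1$, $d\ge0$ and $d+r>a_{ij}$. For every polynomial $f$, we have in $\mathfrak n$*
$$\langle f\,h_d(y_1,\dots,y_r)\mid\operatorname{ad}x_i(z_1)\cdots\operatorname{ad}x_i(z_r)\,x_j(w)\rangle=0.$$

*Proof.* For $r=a_{ij}+1$, relation (3) says that all these brackets vanish. This also settles all larger $r$. For smaller $r$, the case $d=a_{ij}+1-r$ is (3). The remaining cases follow by induction on $r$ and $d$ from
$$h_{d+1}(y_1,\dots,y_r)=y_1h_d(y_1,\dots,y_r)+h_{d+1}(y_2,\dots,y_r),$$
where the last term is zero if $r=1$. ∎

Fix $v\ne0$ and put $n=|v|$. Let $p\in Z_v$ be the sum of all variables and $\varepsilon\in Z_v$ their product. The derivation $\partial:x_{i,k}\mapsto kx_{i,k-1}$ acts on coefficient polynomials as $\sum_a\partial/\partial z_a$. It preserves the relations, so it acts on $U$ and $\mathfrak n$. On $U_v$ it is locally nilpotent and satisfies $[\partial,p]=n$.

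**Lemma 6.** *The operator $p$ is injective on $U_v$. The $Z_v$-submodule $\mathfrak n_v$ is free of finite rank over $\mathbb Q[p]$, and $\varepsilon-(p/n)^n$ acts nilpotently on it.*

*Proof.* Suppose $pm=0$ with $m\ne0$, and take $k$ maximal with $\partial^km\ne0$. Then
$$0=\partial^{k+1}(pm)=(k+1)n\,\partial^km,$$
a contradiction.

The space $\mathfrak n_v$ is the sum of the images of the finitely many $Z_v$-linear maps
$$\beta:g\mapsto\langle g\mid[x_{i_1}(z_1),[x_{i_2}(z_2),\dots,x_{i_n}(z_n)]\cdots]\rangle.$$
We claim that $\beta$ kills a power of the ideal $\mathfrak d=(z_a-z_b:a,b\ge1)$. This is a form of Dong's lemma.

By induction on $n$, the map $\beta$ kills a power of the ideal $(z_a-z_b:a,b\ge2)$. By the Leibniz rule, the bracket is a sum over $b\ge2$ of Lie monomials containing $[x_{i_1}(z_1),x_{i_b}(z_b)]$. The quadratic relations therefore show that $\beta$ kills the ideal generated by $\prod_{b\ge2}(z_1-z_b)^N$, for $N$ large. The common zero set of these two ideals is the diagonal. The claim follows from the Nullstellensatz.

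The ring $\mathbb Q[z_1,\dots,z_n]/\mathfrak d^N$ is finite over $\mathbb Q[p]$, and $\varepsilon-(p/n)^n\in\mathfrak d$. Finally, a finitely generated graded $\mathbb Q[p]$-module on which $p$ is injective is free. ∎

Consequently there are polynomials $B_v\in\mathbb N[q]$ with $\sum_d\dim\mathfrak n_{v,d}\,q^d=B_v(q)/(1-q)$. By PBW,
$$\operatorname{ch}U=\operatorname{Exp}\Big(\sum_{v\ne0}\frac{B_v(q)}{1-q}\tau^v\Big).\tag{7}$$

### 3.2. The vacuum module

The endomorphism $x_{i,k}\mapsto x_{i,k+1}$ acts in weight $v$ as multiplication by $\varepsilon$. Hence $\bigoplus_vU_v[\varepsilon^{-1}]$ is an algebra, and it is a quotient of the free algebra on symbols $x_{i,k}$ with $k\in\mathbb Z$. These symbols generate the Lie subalgebra
$$\mathfrak L=\bigoplus_{v\ne0}\mathfrak n_v[\varepsilon^{-1}].$$
Lemma 5 holds in $\mathfrak L$ for Laurent polynomials $f$. The derivation $\partial$ extends to $\mathfrak L$ by the same formula.

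By Lemma 6, $\mathfrak n\subset\mathfrak L$ and $\mathfrak L_v=\mathfrak n_v[p^{-1}]$. So $\mathfrak L_v/\mathfrak n_v$ has graded dimension $B_v(q)(q^{-1}+q^{-2}+\cdots)$. Put
$$V=U(\mathfrak L)/U(\mathfrak L)\mathfrak n,$$
and let $|0\rangle$ be the image of 1. By PBW,
$$\operatorname{ch}V=\operatorname{Exp}\Big(\sum_{v\ne0}\frac{B_v(q)}{q-1}\tau^v\Big),\tag{8}$$
expanded in powers of $q^{-1}$. In particular, each $V_{v,d}$ is finite-dimensional, and it is zero for $d\gg0$.

Define the fields $X_i(z)=\sum_{k\in\mathbb Z}x_{i,k}z^{-k-1}$. They satisfy
$$[X_i(z),X_i(w)]=0,\qquad(z-w)^{a_{ij}}[X_i(z),X_j(w)]=0,\qquad X_i(z)|0\rangle\in V[[z]].\tag{9}$$

Put $\Delta=\prod_{e:i\to j}\prod_{a,b}(z_{i,a}-z_{j,b})$. List the variables $z_{i,a}$ in some order as $z_1,\dots,z_n$, with colours $i_1,\dots,i_n$. For $\lambda\in V_{v,d}^*$, extended by zero to the other degrees, set
$$f_\lambda=\Delta\cdot\lambda\big(X_{i_1}(z_1)\cdots X_{i_n}(z_n)|0\rangle\big).$$
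By (9), $f_\lambda$ does not depend on the order. Any variable can be put last, so no variable occurs with a negative exponent. The series is homogeneous. Hence $f_\lambda$ is an $\mathfrak S_v$-invariant polynomial, of degree
$$\deg f_\lambda=\deg\Delta-n-d.\tag{10}$$

The map $\lambda\mapsto f_\lambda$ is injective. Indeed, since degrees in each weight space of $V$ are bounded above, the series multiplying $\Delta$ lies in the field $\mathbb Q((z_1))\cdots((z_n))$. Its coefficients, for all orders, determine $\lambda$. Let $\mathcal D_v$ be the span of the $f_\lambda$ over all $d$.

**Lemma 7.** *Let $f\in\mathcal D_v$ and $i\ne j$, and let $w$ be a variable of colour $j$. After $r\ge1$ variables of colour $i$ are set equal to $z$, the polynomial $f$ is divisible by $(z-w)^{a_{ij}(r-1)}$.*

*Proof.* Write $a=a_{ij}$. Put the $r+1$ variables concerned last, and expand in the other variables. Each coefficient of $f$ is then a finite combination, with polynomial coefficients, of elements of $\mathcal D_{r\delta_i+\delta_j}$. So we may assume $v=r\delta_i+\delta_j$.

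The derivation $\partial$ acts on $V$, kills $|0\rangle$, and satisfies $[\partial,X_i(z)]=-X_i'(z)$. Since $\Delta$ is translation invariant,
$$f_{\lambda\circ\partial}=-\Big(\sum_b\frac{\partial}{\partial z_b}+\frac{\partial}{\partial w}\Big)f_\lambda.$$
Thus $\mathcal D_v$ is stable under simultaneous translation of all variables. It is therefore enough to show that $f_\lambda(z,\dots,z,0)$ is divisible by $z^{a(r-1)}$ for every $\lambda$.

Let $m=x_{j,-1}|0\rangle$. Write $X_i=X^++X^-$, where $X^-(z)=\sum_{k\ge0}x_{i,k}z^{-k-1}$. For $s\ge1$,
$$X^-(z)^sm=\sum_{d\ge0}z^{-d-s}\big\langle w^{-1}h_d(z_1,\dots,z_s)\ \big|\ \operatorname{ad}x_i(z_1)\cdots\operatorname{ad}x_i(z_s)\,x_j(w)\big\rangle\,|0\rangle.$$
We may replace $h_d(z_1,\dots,z_s)$ by $h_d(z_1-w,\dots,z_s-w)$, because the difference is divisible by $w$ and $\mathfrak n|0\rangle=0$. By Lemma 5, the terms with $d+s>a$ vanish.

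So $X^-(z)^sm$ has a pole of order at most $a$ for every $s$. Since $X^+$ and $X^-$ commute, the binomial formula gives $X_i(z)^rm\in z^{-a}V[[z]]$. Hence
$$f_\lambda(z,\dots,z,0)=\pm z^{ar}\lambda(X_i(z)^rm)$$
is divisible by $z^{a(r-1)}$. ∎

### 3.3. The upper bound

**Proposition 8.** *Coefficientwise,*
$$\operatorname{ch}V\le\operatorname{Exp}\Big(\sum_{v\ne0}\frac{A_v(q)}{q-1}\tau^v\Big).$$

*Proof.* Let $\mu=(\mu^i)$ be a tuple of partitions with $|\mu^i|=v_i$. Divide the variables of colour $i$ into blocks of sizes $\mu^i_b$. Let $f|_\mu$ be the result of setting the variables of the $b$-th block equal to $u_{i,b}$.

Order partitions lexicographically, and order the tuples $\mu$ lexicographically using an order on $I$. Filter $\mathcal D_v$ by the subspaces
$$\mathcal D^\mu=\{f\in\mathcal D_v:\ f|_\nu=0\text{ for all }\nu>\mu\}.$$
Specialization at the smallest $\mu$ is injective. So the successive quotients of this filtration are the spaces $\mathcal D^\mu|_\mu$. Let $f\in\mathcal D^\mu$, and consider two blocks of sizes $r\ge s$, with variables $u,u'$.

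*Blocks of different colours $i,j$.* Specialize the first block. By Lemma 7, the result is divisible by $(u-w)^{a_{ij}(r-1)}$ for each of the $s$ variables $w$ of the second block. Hence $f|_\mu$ is divisible by $(u-u')^{a_{ij}(rs-s)}$.

*Blocks of the same colour.* Specialize every block except the second, and let $w$ be a variable of the second block. Replacing the parts $r,s$ by $r+1,1,\dots,1$ increases $\mu$. So the polynomial vanishes identically on $w=u$. Differentiate this identity with respect to the common value of the $r+1$ equal variables. By symmetry, the derivative in $w$ also vanishes on $w=u$. Thus $(u-w)^2$ divides the polynomial for each $w$, and $f|_\mu$ is divisible by $(u-u')^{2s}$.

Let $\Pi_\mu$ be the product of all these pairwise coprime factors. Its degree is
$$\sum_i\big((\mu^i,\mu^i)-v_i\big)+\sum_{e:i\to j}\big(v_iv_j-(\mu^i,\mu^j)\big).$$
The quotient $f|_\mu/\Pi_\mu$ is invariant under permutations of blocks with the same size and colour. If this quotient has degree $k$, then (10) gives
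$$d=\sum_{e:i\to j}(\mu^i,\mu^j)-\sum_i(\mu^i,\mu^i)-k.$$
So the contribution of $\mathcal D^\mu|_\mu$ to $\operatorname{ch}V$ is at most the $\mu$-th term of Hua's formula (F5). ∎

### 3.4. Proof of Theorem 3, and of Theorem 1 without loops

We prove by induction on $|v|$ that $U_v\to Y_{0,v}$ is bijective and that $B_v=A_v$.

Assume $B_u=A_u$ for $0<|u|<|v|$. Comparing (8) with Proposition 8 shows that all coefficients of
$$(B_v(q)-A_v(q))(q^{-1}+q^{-2}+\cdots)$$
are nonpositive. Its coefficients in negative degrees equal $B_v(1)-A_v(1)$. Hence $B_v(1)\le A_v(1)$.

Let $N$ be the kernel of the surjection $U_v\to Y_{0,v}$. By (7) and (F4),
$$\sum_d\dim N_d\,q^d=\frac{B_v(q)-A_v(q)}{1-q}.$$
For large $d$ this gives $\dim N_d=B_v(1)-A_v(1)\le0$. So $N$ vanishes in large degrees. But $N$ is stable under $p$, which raises degrees and is injective by Lemma 6. Hence $N=0$ and $B_v=A_v$. This proves Theorem 3.

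Now restore the parameters. By (F1), the surjection $F/J\to Y^1$ splits as a map of $R$-modules. Its kernel $N'$ therefore satisfies $N'\otimes_R\mathbb Q=\ker(U\to Y_0)=0$. Since $N'$ is nonnegatively graded, Nakayama's lemma gives $N'=0$. This proves Theorem 1 for quivers without loops. ∎

### 3.5. Proof of Theorem 2(1)

It suffices to show that $\rho^r_{ij}(1)$ is not in the ideal generated by the components of $J$ of smaller weight. We may check this with all parameters zero.

The element $\rho^r_{ij}(1)$ has degree $a_{ij}+1-r$. Apart from the commutators $[x_{i,k},x_{i,l}]$, all our relations of smaller weight have larger degree. So it is enough to show that $\rho^r_{ij}(1)$ is nonzero modulo these commutators. This holds because its component on the word $ji\cdots i$ has coefficient $\pm h_{a_{ij}+1-r}(y)$, which is nonzero and symmetric in the $z_b$. ∎

## 4. Arbitrary quivers

### 4.1. Completions

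We extend scalars to $\mathbb C$, which does not affect (5). Fix $v$. A *point* $\xi$ assigns complex values to $\hbar$, the $t_e$ and the $z_{i,a}$. Call it *$S$-generic* if no element of $S$ vanishes at it. A hat denotes completion of a $Z_v$-module at the maximal ideal defined by $\xi$.

We use the following principle.

> $(*)$ If a finitely generated $Z_v$-module $N$ satisfies $\widehat N=0$ at every $S$-generic point, then $S^{-1}N=0$.

Indeed, the support of $N$ is covered by countably many hyperplanes defined by elements of $S$. Each of its finitely many irreducible components lies in one of them. So an element of $S$ annihilates $N$. The same argument applies to any multiplicative set generated by countably many linear forms.

Let $M$ be the multiset of pairs $(i,z_{i,a}(\xi))$. Each polynomial summand of $F_v$ is finite over $Z_v$, so
$$\widehat F_v=\bigoplus_{\mathbf s}\mathcal O_{\mathbf s},\qquad\mathcal O_{\mathbf s}=\widehat R[[z_1-c_1,\dots,z_n-c_n]].\tag{11}$$
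Here $\mathbf s=((i_1,c_1),\dots,(i_n,c_n))$ runs over the distinct orderings of $M$.

We regard $\widehat\pi$ as taking values in the ring of formal power series at $\xi$. On $\mathcal O_{\mathbf s}$ it is given by (4), with the sum restricted to those $\varphi$ for which each $\varphi(z_a)$ has value $c_a$ at $\xi$.

### 4.2. Surjectivity

The argument here is in the spirit of [N], with control of the denominators. Since $\Gamma_{i,1}\in S$, we have $\pi(F)\subset S^{-1}Y^1$. By (F3) and $(*)$, it remains to show that $\Gamma_{i,l}$ lies in the image of $\widehat\pi$ at each $S$-generic point, for $v=l\delta_i$. Below, $e$ runs over the loops at $i$.

Form a directed graph on the distinct values of the variables. Draw $c\to c'$ when $c\ne c'$ and $c-c'$ is the value at $\xi$ of $-\hbar$ or of some $t_e+\hbar$.

This graph has no oriented cycle. A cycle involving some $t_e$ would make an element of $S$ vanish. A cycle involving only $-\hbar$ would force $\hbar(\xi)=0$, contradicting $c\ne c'$.

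Choose an ordering $\mathbf s=(c_1,\dots,c_l)$ with no arrow $c_a\to c_b$ for $a<b$. Then
$$u=\prod_{a<b}\prod_e(t_e+\hbar-z_a+z_b)\prod_{\substack{a<b\\c_a\ne c_b}}\frac{z_a-z_b+\hbar}{z_a-z_b}$$
is a unit in $\mathcal O_{\mathbf s}$. Put $g=u^{-1}\prod_e\big(t_e^{\,l}\prod_{a<b}(t_e+z_b-z_a)\big)\in\mathcal O_{\mathbf s}$. Then
$$g\prod_{a<b}\zeta_{ii}(z_a-z_b)=\Gamma_{i,l}\prod_{\substack{a<b\\c_a=c_b}}\frac{z_a-z_b+\hbar}{z_a-z_b}.$$
By (6), $\widehat\pi(g)$ is a positive integer times $\Gamma_{i,l}$. This proves the first equality in (5).

### 4.3. Removing the loops locally

Fix $v$ and an $S$-generic point $\xi$. Let $I'$ be the finite set of pairs $(i,\,c+\mathbb Z\hbar(\xi))$ with $(i,c)\in M$. Each variable now has a colour in $I'$, which defines a dimension vector $v'\in\mathbb N^{I'}$. The letters $i',j'$ will denote elements of $I'$ lying over $i,j$.

A *lift* of an arrow $e:i\to j$ is a triple $(e,i',j')$. Call it *resonant* if
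$$c-c'-t_e(\xi)\in\mathbb Z\hbar(\xi),$$
where $c,c'$ represent the classes of $i',j'$. Since $\xi$ is $S$-generic, a resonant lift has $i'\ne j'$.

Let $Q'$ be any quiver with vertex set $I'$ whose arrows are a set of lifts with $i'\ne j'$, containing all resonant lifts. Give each lift of $e$ the parameter $t_e$. Define $F',J',P',\zeta',\rho',\pi'$ for $Q'$, over the ring $R$.

The quiver $Q'$ has no loops. Our choice of parameters amounts to passing to a subtorus of its torus containing $\theta,\theta^*$, followed by a polynomial extension of scalars. By §3.4 and (F2),
$$\ker\pi'=J'.\tag{12}$$

Let $\epsilon=1$ if $i=j$ and $i'\ne j'$, and $\epsilon=0$ otherwise. Define polynomials
$$C_{i'j'}=P_{ij}/P'_{i'j'},\qquad\kappa_{i'j'}(x)=C_{j'i'}(-x)\,\big(x(x-\hbar)\big)^\epsilon.$$
Define an $R$-linear map $\Phi:F'\to F$ by
$$\Phi\langle g\mid x_{i_1'}(z_1)\cdots x_{i'_n}(z_n)\rangle=\Big\langle g\prod_{a<b}\kappa_{i'_ai'_b}(z_a-z_b)\ \Big|\ x_{i_1}(z_1)\cdots x_{i_n}(z_n)\Big\rangle.$$
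Its restriction $F'_{v'}\to F_v$ is linear over $Z_v\subset Z'_{v'}$.

**Lemma 9.**

1. $\Phi(J')\subset\ker\pi$.
2. *$\Phi(J')$ lies in the two-sided ideal generated by the elements $\Phi(\rho'^{\,r}_{i'j'}(f))$.*
3. *The inclusion $\Phi(J'_{v'})\subset(\ker\pi)_v$ becomes an equality after completion at $\xi$.*

*Proof.* (1) We have $\kappa_{i'j'}\zeta_{ij}=\sigma_{i'j'}\zeta'_{i'j'}$, where
$$\sigma_{i'j'}(x)=C_{i'j'}(x)\,C_{j'i'}(-x)\,(x^2-\hbar^2)^\epsilon=\sigma_{j'i'}(-x).$$
Hence $\sigma=\prod_{a<b}\sigma_{i'_ai'_b}(z_a-z_b)$ does not depend on the ordering of the variables, and is a nonzero element of $Z'_{v'}$. By (4),
$$\pi\Phi(g)=\sum_{\gamma\in\mathfrak S_v/\mathfrak S_{v'}}\gamma\big(\sigma\,\pi'(g)\big).$$
The same formula holds in every weight, and it proves (1).

(2) The ideal $J'$ is spanned by elements $m_1\rho'^{\,r}_{i'j'}(f)m_2$, where $m_1,m_2$ are monomials in the generators. Consider the factors $\kappa$ involving one variable of the relation and one variable of $m_1$ or $m_2$. Their product is independent of the summation index $k$ and is symmetric in $z_1,\dots,z_r$. Expand it in the outer variables and absorb the coefficients into $f$. The factors involving two outer variables only change the outer monomials.

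(3) The completion of $F'_{v'}$ over $Z'_{v'}$ at $\xi$ is the same direct sum (11). It is a direct summand of $F'_{v'}\otimes_{Z_v}\widehat Z_v$, and the analogous statement holds for $J'_{v'}$.

On the summand $\mathcal O_{\mathbf s}$, the map $\widehat\Phi$ is multiplication by $\prod_{a<b}\kappa_{i'_ai'_b}(z_a-z_b)$. This is a unit, for two reasons:

- The factors of $C_{j'i'}(-x)$ are $t_e-x$ for omitted lifts $i'\to j'$, and $t_e+\hbar+x$ for omitted lifts $j'\to i'$. They do not vanish at the point, because omitted lifts are not resonant.
- The factor $x(x-\hbar)$ occurs only when the value of $x$ is not in $\mathbb Z\hbar(\xi)$.

So $\widehat\Phi$ is an isomorphism from this completion of $F'_{v'}$ onto $\widehat F_v$.

On $\mathcal O_{\mathbf s}$, the formulas for $\widehat\pi$ and $\widehat{\pi'}$ involve the same bijections $\varphi$. Therefore $\widehat\pi\,\widehat\Phi=\sigma\,\widehat{\pi'}$. The power series ring is a domain and completion is exact. By (12),
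$$\ker\widehat\pi=\widehat\Phi(\ker\widehat{\pi'})=\widehat\Phi\big(\widehat{J'_{v'}}\big).\qquad∎$$

### 4.4. End of the proof of Theorem 1

Take for $Q'$ the quiver containing all lifts with $i'\ne j'$. Then $P'_{i'j'}=P_{ij}$ for $i'\ne j'$, and $P'_{i'i'}=1$. Hence
$$\kappa_{i'j'}(x)=\begin{cases}1&\text{if }i\ne j,\\ x(x-\hbar)&\text{if }i=j,\ i'\ne j',\\ P_{ii}(-x)&\text{if }i'=j'.\end{cases}$$
From the definition of $E_k$, and from (2) when $i'=j'$, we obtain
$$\Phi(\rho'^{\,r}_{i'j'}(f))=\begin{cases}\rho^r_{ii}(f\,y_1\cdots y_r)&\text{if }i=j,\ i'\ne j',\\ \rho^r_{ij}(f)&\text{otherwise.}\end{cases}$$

By Lemma 9(2), $\Phi(J')\subset J$. By Lemma 9(3), the completion of $(\ker\pi/J)_v$ vanishes at every $S$-generic point. Principle $(*)$ gives the second equality in (5). This proves Theorem 1. ∎

### 4.5. Proof of Theorem 2(2)

Enlarge $S$ to a multiplicative set $\widetilde S$ by adding, for all $n\in\mathbb Z$, the nonzero forms

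- $t_e-t_{e'}+n\hbar$, for distinct arrows $e,e':i\to j$;
- $t_e+t_{e'}+n\hbar$, for arrows $e:i\to j$ and $e':j\to i$.

At an $\widetilde S$-generic point, take for $Q'$ the quiver of resonant lifts only. Two distinct resonant lifts joining the same pair of vertices would make one of the new forms vanish. So all $a'_{i'j'}\le1$, and the defining relations of $J'$ involve at most three generators.

Let $\mathcal J$ be the ideal generated by the spaces $(\ker\pi)_u$ with $|u|\le3$. Its weight spaces are $Z_v$-submodules, since the power sums act by derivations. Lemma 9(1) and (2) give $\Phi(J')\subset\mathcal J$. Lemma 9(3) and $(*)$ then give $\widetilde S^{-1}\ker\pi=\widetilde S^{-1}\mathcal J$.

By Theorem 1, $S^{-1}(\ker\pi)_u=S^{-1}J_u$. For $|u|\le3$, only relations with $r\le2$ contribute to $J_u$. These relations therefore present $\widetilde S^{-1}Y^1$, and hence $Y_K$. ∎
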